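\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{construction}[thm]{Construction}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Id}{Id}

\title[Spectral rigidity of complex projective spaces]{Holonomy along closed geodesics and spectral rigidity of complex projective spaces in every degree}
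\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact K\"ahler manifold whose Laplacian on $p$-forms has, for a single value of $p$, the spectrum of the Fubini--Study metric on $\bP^n$ is holomorphically isometric to $\bP^n$. There is no restriction on $n$ or $p$, so this settles a question studied by Tanno, Chen--Vanhecke, Goldberg and Li. The hardest cases form an infinite family, given by a Pell equation, in which the total scalar curvature drops out of the heat trace. There, we recover the holonomy along closed geodesics from the spectrum and use it to produce a further heat invariant. For $n \ge 2$, asymptotic agreement of the spectra suffices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The spectrum on $p$-forms and the Fubini--Study metric}

Let $X$ be a compact, connected K\"ahler manifold. Write
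\[
\lambda^p_1(X) \le \lambda^p_2(X) \le \cdots
\]
for the eigenvalues of the Hodge Laplacian $\Delta_p$ on $p$-forms, repeated according to multiplicity. We always equip $\bP^n$ with the Fubini--Study metric of holomorphic sectional curvature $4$. The following question has been studied since the early 1970s; see \cite{Li18} for this formulation and for its history.

\begin{question}\label{q:main}
Fix $n \ge 1$ and $0 \le p \le 2n$. If $\lambda^p_j(X) = \lambda^p_j(\bP^n)$ for all $j$, is $X$ holomorphically isometric to $\bP^n$?
\end{question}

The traditional approach compares the first three coefficients of the expansion
\begin{equation}\label{eq:heat}
\Tr e^{-t\Delta_p} = (4\pi t)^{-n}\bigl(a_0 + a_1 t + a_2 t^2 + O(t^3)\bigr).
\end{equation}
It meets two obstacles. First, $a_2$ is the integral of a quadratic form in the curvature, and this form is in general indefinite. Second, $a_1$ is a constant multiple of the total scalar curvature, and the constant may be zero.

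\subsubsection*{Exceptional pairs}

We call $(n,p)$ \emph{exceptional} if the second problem occurs. This happens precisely when
\begin{equation}\label{eq:pell}
3(n-p)^2 = n(n+1).
\end{equation}
There are infinitely many exceptional pairs. For them, the densities of $a_0$, $a_1$ and $a_2$ do not even distinguish $\bP^n$ from a ball quotient; see Section~\ref{sec:examples}.

\subsection{Main results}

We answer Question~\ref{q:main} for all pairs $(n,p)$.

\begin{thm}[Spectral rigidity in every degree]\label{thm:main}
Let $n \ge 1$ and $0 \le p \le 2n$. For a compact, connected K\"ahler manifold $X$, the following are equivalent.
\begin{enumerate}
\item We have $\lambda^p_j(X) = \lambda^p_j(\bP^n)$ for all $j$.
\item The manifold $X$ is holomorphically isometric to $\bP^n$.
\end{enumerate}
\end{thm}

\begin{rem}[Earlier work]
By Hodge duality, one may assume that $p \le n$. Tanno proved the theorem for $p=0$ and $n \le 6$ in \cite{Tan73}, and for $p=1$ and $8 \le n \le 51$ in \cite{Tan74}. Chen and Vanhecke \cite{CV80} treated $p=2$ and $n \ne 8$; for $n=8$ see \cite{Gol84, Li18}. The closest earlier result is due to Li \cite{Li18}, who covers positive even $p$ as long as $(n,p)$ is not exceptional. He uses that $b_p(X)=1$ then forces $b_2(X)=1$. For $p=0$ and for odd $p$, further cases were known under the additional hypothesis that $c_1(X)$ is proportional to the K\"ahler class, \cite{CV80, Li18b}. As in these papers, $X$ is assumed to be K\"ahler. We make no claim about arbitrary Riemannian manifolds.
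\end{rem}

In dimension two or more, the proof sees only the large eigenvalues, and those only approximately.

\begin{thm}[Asymptotic spectral rigidity]\label{thm:asymp}
Let $n \ge 2$ and $0 \le p \le 2n$. Let $X$ be a compact, connected K\"ahler manifold such that
\begin{equation}\label{eq:asymp}
\lambda^p_j(X) - \lambda^p_j(\bP^n) = o\bigl(1/\lambda^p_j(\bP^n)\bigr) \qquad \text{as } j \to \infty.
\end{equation}
Then $X$ is holomorphically isometric to $\bP^n$.
\end{thm}

Both theorems are proved in Section~\ref{ssec:proofmain}.

\subsection{Periodic geodesic flows}

The first obstacle disappears once the complex manifold underlying $X$ is known, because $a_2$ differs from a positive multiple of the Calabi functional only by Chern numbers. To identify the complex manifold, we observe that the spectrum forces the geodesic flow to be periodic, and apply the following criterion.

\begin{prop}[Criterion for projective space]\label{prop:criterion}
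Let $X$ be a compact, connected K\"ahler manifold of dimension $n$ whose geodesic flow is periodic. If $X$ has the same volume and the same total scalar curvature as $\bP^n$, then there is a biholomorphic map $X \to \bP^n$ that identifies the K\"ahler classes.
\end{prop}

The proof, in Section~\ref{ssec:proofcrit}, combines the theorems of Bott--Samelson and Kobayashi--Ochiai. That clustering of eigenvalues forces periodicity is a classical principle, due to Duistermaat--Guillemin \cite{DG75} and Helton \cite{Hel77}. Zelditch \cite{Zel96} used it to study Laplacians whose multiplicities are those of a symmetric space of rank one.

\subsection{Hearing the holonomy}

For exceptional pairs, the total scalar curvature has to be found elsewhere. The following statement, proved in Section~\ref{ssec:proofhol}, is the main new ingredient.

\begin{prop}[The spectrum determines the holonomy]\label{prop:holonomy}
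Let $(n,p)$ be exceptional, and let $X$ be a compact, connected K\"ahler manifold that satisfies \eqref{eq:asymp}. Then, for every unit tangent vector $v$, the geodesic with initial vector $v$ closes up smoothly at time $\pi$. Parallel transport along it is $+\Id$ on the complex line $\bC v$ and $-\Id$ on the orthogonal complement of that line.
\end{prop}

It follows that $e^{i\pi\sqrt{\Delta_p}}$ agrees, up to a constant factor and a compact operator, with an involution built from $\partial$ and $\bar\partial$. The spectrum therefore detects the two eigenspaces of this involution separately, and the heat trace on either of them does contain the total scalar curvature.

\section{Conventions and standard facts}

\subsection{Global conventions}

Manifolds are connected and without boundary, and differential forms have complex coefficients. For a K\"ahler manifold $X$ of complex dimension $n$, we write $m := 2n$. We denote the K\"ahler form by $\omega$ and the Riemannian curvature tensor, Ricci tensor and scalar curvature by $\Rm$, $\Ric$ and $s$. Functions are integrated against the Riemannian volume. On $\bP^n$, we have $\Vol = \pi^n/n!$ and $s = 4n(n+1)$.

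We identify tangent and cotangent vectors using the metric. The unit sphere bundle $SX$ carries the geodesic flow $\phi_t$ and the Liouville probability measure. For $v \in SX$, let $H_t(v)$ be parallel transport from time $0$ to time $t$ along the geodesic with initial vector $v$. This map is complex linear and isometric. Finally, $\rho_v$ denotes the reflection of the tangent space that is $-\Id$ on $\bC v$ and $+\Id$ on $(\bC v)^\perp$.

\subsection{Heat invariants and Chern numbers}

Set
\[
C_0 := \binom{m}{p}, \qquad C_1 := \binom{m-2}{p-1}, \qquad C_2 := \binom{m-4}{p-2},
\]
where $\binom{a}{b} := 0$ unless $0 \le b \le a$, and consider the integrals
\[
I_1 := \int_X \bigl(s^2 - 2|\Ric|^2\bigr), \qquad I_2 := \int_X \bigl(|\Rm|^2 - 4|\Ric|^2 + s^2\bigr).
\]

\begin{fact}[Heat coefficients, \cite{Pat70}]\label{fact:patodi}
The coefficients in \eqref{eq:heat} are
\begin{align*}
a_0 &= C_0 \Vol(X), \qquad\qquad a_1 = \Bigl(\frac{C_0}{6} - C_1\Bigr)\int_X s, \\
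a_2 &= \frac{C_0}{360}\int_X \bigl(2|\Rm|^2 - 2|\Ric|^2 + 5s^2\bigr) \\
&\qquad - \frac{C_1}{12}\int_X \bigl(|\Rm|^2 - 6|\Ric|^2 + 2s^2\bigr) + \frac{C_2}{2} I_2.
\end{align*}
\end{fact}

Rearranging the last formula gives
\begin{equation}\label{eq:a2}
a_2 = \frac{C_0}{60}\int_X s^2 + \frac{C_0}{360}(2I_2 - 3I_1) - \frac{C_1}{12}(I_1+I_2) + \frac{C_2}{2} I_2.
\end{equation}

\begin{fact}[{Chern--Weil formulas, \cite{Apt55}, \cite[Ch.~2]{Bes87}}]\label{fact:apte}
On a compact K\"ahler manifold of dimension $n$,
\[
\int_X s = \frac{4\pi}{(n-1)!}\, c_1(X)\cdot[\omega]^{n-1}.
\]
If $n=1$, then $I_1 = I_2 = 0$. If $n \ge 2$, then
\[
I_1 = \frac{16\pi^2}{(n-2)!}\, c_1(X)^2\cdot[\omega]^{n-2}, \qquad I_2 = \frac{32\pi^2}{(n-2)!}\, c_2(X)\cdot[\omega]^{n-2}.
\]
\end{fact}

\subsection{Exceptional pairs}

\begin{lem}[Arithmetic of exceptional pairs]\label{lem:arith}
Equation~\eqref{eq:pell} is equivalent to $C_0 = 6C_1$. If it holds, then
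\[
n \ge 3, \qquad 0<p<m, \qquad n \not\equiv 2 \pmod 4, \qquad 6C_2 < C_1.
\]
\end{lem}

\begin{proof}
We have $C_1/C_0 = p(m-p)/(m(m-1))$ and $p(m-p) = n^2-(n-p)^2$. This gives the equivalence, and shows that $0<p<m$. There are no solutions with $n \le 2$. If $n$ is even, then $n-p$ is even by \eqref{eq:pell}, so $4$ divides $n(n+1)$ and hence $n$. Finally,
\[
\frac{6C_2}{C_1} = \frac{6(p-1)(m-p-1)}{(m-2)(m-3)} = \frac{m^2-7m+6}{m^2-5m+6} < 1. \qedhere
\]
\end{proof}

\subsection{The wave group}

Write $P := \sqrt{\Delta_p}$. Let $\Psi^0$ be the algebra of classical pseudodifferential operators of order zero on $p$-forms. The principal symbol $\sigma_A$ of $A \in \Psi^0$ assigns to every unit vector $v \in T_xX$ an endomorphism of $\Lambda^p T^*_xX \otimes \bC$. Every smooth assignment of this kind occurs, and $A$ is compact on $L^2$ if and only if $\sigma_A = 0$. The following results are standard. See \cite{DG75} for the wave group and \cite{JS07} for the vector-valued statements.

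\begin{fact}[Egorov's theorem and the local Weyl law]\label{fact:wave}
On a compact Riemannian manifold $X$, the following hold.
\begin{enumerate}
\item\label{it:fio} The operator $e^{itP}$ is a Fourier integral operator of order zero associated with the geodesic flow. In particular, $e^{itP} \in \Psi^0$ if $\phi_t = \Id$.
\item\label{it:egorov} If $A \in \Psi^0$, then $e^{itP}Ae^{-itP} \in \Psi^0$, with principal symbol
\[
v \mapsto \Lambda^p H_t(v)^{-1} \circ \sigma_A(\phi_t v) \circ \Lambda^p H_t(v).
\]
\item\label{it:weyl} If $A \in \Psi^0$, then
\[
\lim_{t \downarrow 0} \frac{\Tr(Ae^{-tP})}{\Tr e^{-tP}} = \frac{1}{C_0}\int_{SX} \tr \sigma_A.
\]
\end{enumerate}
\end{fact}

\section{K\"ahler manifolds with periodic geodesic flow}

\subsection{The cohomology ring}

We need the theorem of Bott and Samelson \cite{Bot54, Sam63} with integer coefficients, and without assuming that all geodesics have the same least period. This version is known to follow from a result of McCleary; compare \cite{FLS15}. We include the short argument.

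\begin{fact}[Betti numbers of loop spaces, \cite{McC87}]\label{fact:mccleary}
Let $Y$ be a simply connected finite CW complex and let $q$ be a prime. If the algebra $H^*(Y,\bF_q)$ requires at least two generators, then the $\bF_q$-Betti numbers of the based loop space of $Y$ are unbounded.
\end{fact}

\begin{lem}[Integral cohomology]\label{lem:ring}
Let $X$ be a compact K\"ahler manifold of dimension $n$ such that $\phi_T = \Id$ for some $T>0$. Then $X$ is simply connected and
\[
H^*(X,\bZ) = \bZ[h]/(h^{n+1}), \qquad \deg h = 2.
\]
\end{lem}

\begin{proof}
Choose $x \in X$ and a regular value $y \ne x$ of $\exp_x$. There are finitely many geodesics from $x$ to $y$ of length less than $T$, say $N$. Every geodesic from $x$ to $y$ is obtained by prolonging one of them by a multiple of $T$. All geodesics issuing from $x$ return to $x$ at the times $kT$, so these times are conjugate. By the Morse index theorem, each prolongation by $T$ strictly increases the index. There are thus at most $N$ geodesics of any given index. By \cite[Thm.~17.3]{Mil63}, the loop space of $X$ has the homotopy type of a CW complex with at most $N$ cells in each dimension.

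Consequently, $\pi_1(X)$ is finite, and the loop space of the universal cover $Y$ has bounded Betti numbers over every field. By Fact~\ref{fact:mccleary}, the algebra $H^*(Y,\bF_q)$ has a single generator, for every prime $q$. Since $Y$ is compact, K\"ahler and simply connected, this generator has degree two. Hence $H^*(Y,\bF_q)$ is a polynomial algebra truncated above degree $2n$. As this holds for all $q$, the integral cohomology of $Y$ is torsion free and is generated as a ring by a generator of $H^2(Y,\bZ) \cong \bZ$.

A deck transformation preserves the K\"ahler class, and therefore acts trivially on cohomology. Its Lefschetz number is $n+1$, so it has a fixed point and is the identity. It follows that $Y = X$.
\end{proof}

\subsection{An obstruction to line fields}

\begin{lem}[Even line fields]\label{lem:line}
Let $X$ be a compact K\"ahler manifold of dimension $n \ge 2$ with $H^*(X,\bZ) = \bZ[h]/(h^{n+1})$. Suppose that there is a continuous family of complex lines $\ell_v \subset (\bC v)^\perp$, for $v \in SX$, such that $\ell_{-v} = \ell_v$. Then $n \equiv 2 \pmod 4$.
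\end{lem}

\begin{proof}
We use cohomology with coefficients in $\bF_2$. The cohomology rings of $X$ and $\bP^n$ agree, and so do the Steenrod squares, since $\operatorname{Sq}(h) = h+h^2$. Wu's formula, \cite[\S 11]{MS74}, therefore gives the total Stiefel--Whitney class $w(TX) = (1+h)^{n+1}$.

Let $B := SX/\{\pm 1\}$ be the real projectivisation of $TX$, and let $x \in H^1(B)$ be the class of the tautological real line bundle. By the Leray--Hirsch theorem, the monomials $h^a x^b$ with $a \le n$ and $b \le 2n-1$ form a basis of $H^*(B)$. Set $u := x^2$.

By assumption, the pull-back of $TX$ to $B$ splits as $\bC v \oplus \ell \oplus F$, where $F$ has real rank $2n-4$. The first summand is the sum of two copies of the tautological bundle, so $w(\bC v) = 1+u$. Since $\ell$ is a complex line bundle, $w(\ell) = 1+\alpha u + \beta h$ with $\alpha, \beta \in \bF_2$. Thus
\[
w(F) = \frac{(1+h)^{n+1}}{(1+u)(1+\alpha u+\beta h)}.
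\]
As $w_{2n-2}(F) = 0$, the coefficients of the basis elements $u^{n-1}$ and $hu^{n-2}$ in this series vanish.

The coefficient of $u^{n-1}$ is $1+\alpha+\dots+\alpha^{n-1}$. Its vanishing means that $\alpha = 1$ and that $n$ is even. The part of $w(F)$ that is linear in $h$ is then
\[
h\cdot\bigl((n+1)(1+u)^{-2} + \beta(1+u)^{-3}\bigr).
\]
The coefficient of $hu^{n-2}$ is therefore $(n+1)(n-1) + \beta\binom{n}{2} = 1 + \beta\binom n2$. It follows that $\binom n2$ is odd, so $n \equiv 2 \pmod 4$.
\end{proof}

\section{The wave group at half the period}

Throughout this section, $X$ is a compact K\"ahler manifold of dimension $n$.

\subsection{Symbols and holonomy}

\begin{lem}[Periods of the wave group]\label{lem:period}
Let $T>0$.
\begin{enumerate}
\item\label{it:per1} If $e^{iTP}$ is a scalar plus a compact operator, then $\phi_T = \Id$.
\item\label{it:per2} If $\phi_T = \Id$, then the principal symbol of $e^{iTP}$ is $\varepsilon(v)\cdot\Lambda^p H_T(v)^{-1}$, for a continuous function $\varepsilon \colon SX \to S^1$.
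\end{enumerate}
\end{lem}

\begin{proof}
In the first case, conjugation by $e^{iTP}$ does not change principal symbols. Applied to scalar symbols, Fact~\ref{fact:wave}(\ref{it:egorov}) gives $f \circ \phi_T = f$ for all $f \in C^\infty(SX)$.

In the second case, $e^{iTP}$ lies in $\Psi^0$ and has a unitary symbol. By Fact~\ref{fact:wave}(\ref{it:egorov}), the value of this symbol at $v$ induces the same inner automorphism of the full matrix algebra as $\Lambda^p H_T(v)^{-1}$. The two thus differ by a scalar.
\end{proof}

\subsection{The mean value of an operator}

\begin{defn}[Mean value]
Fix an ultrafilter on $(0,1)$ that converges to $0$. For a bounded operator $B$ on square-integrable $p$-forms, let $\tau(B)$ be the limit along this ultrafilter of $\Tr(Be^{-tP})/\Tr e^{-tP}$.
\end{defn}

The functional $\tau$ is positive, with $\tau(\Id) = 1$. It vanishes on compact operators, because $\Tr e^{-tP} \to \infty$. On $\Psi^0$, it is computed by Fact~\ref{fact:wave}(\ref{it:weyl}). Moreover,
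\begin{equation}\label{eq:cyclic}
\tau(AB) = \tau(BA) \qquad \text{for } A \in \Psi^0 \text{ and } B \text{ bounded}.
\end{equation}
Indeed, $[P,A]$ is bounded because the principal symbol of $P$ is scalar. The identity
\[
[A, e^{-tP}] = \int_0^t e^{-rP}[P,A]\,e^{-(t-r)P}\,dr
\]
bounds the trace norm of $[A,e^{-tP}]$ by $t\cdot\|[P,A]\|\cdot\Tr e^{-tP/2}$. By Weyl's law, this is $O(t)\cdot\Tr e^{-tP}$.

\begin{lem}[Halving the period]\label{lem:half}
If $\phi_{2\pi} = \Id$ and $\tau(e^{i\pi P}) \ne 0$, then $\phi_\pi = \Id$.
\end{lem}

\begin{proof}
Write $W := e^{i\pi P}$ and suppose that $\phi_\pi \ne \Id$. Then $\phi_\pi$ is a non-trivial smooth involution of the connected manifold $SX$, so its fixed point set is a closed set of measure zero. Given $\delta>0$, we can therefore find smooth real functions $f_0, \dots, f_N$ on $SX$ with
\[
\sum_i f_i^2 = 1, \qquad \int_{SX} f_0^4 < \delta^2, \qquad f_i\cdot(f_i\circ\phi_\pi) = 0 \quad \text{for } i \ge 1.
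\]
Choose self-adjoint operators $A_i \in \Psi^0$ with symbols $f_i\cdot\Id$. For $i \ge 1$, the operator $A_iWA_i = A_i(WA_iW^{-1})W$ is compact by Egorov's theorem. Hence $\tau(WA_i^2) = 0$ by \eqref{eq:cyclic}. The Cauchy--Schwarz inequality now gives
\[
|\tau(W)| = |\tau(WA_0^2)| \le \tau(A_0^4)^{1/2} < \delta.
\]
As $\delta$ was arbitrary, this contradicts $\tau(W) \ne 0$.
\end{proof}

\subsection{The K\"ahler involution}

\begin{construction}[The involution $R$]\label{cons:R}
Let $G$ be the Green operator of the Hodge Laplacian. By the K\"ahler identities, $2\partial\partial^*G$ and $2\bar\partial\bar\partial^*G$ are orthogonal projections that commute with each other and with the Laplacian. On $p$-forms, set
\[
R := (\Id - 4\partial\partial^*G)(\Id - 4\bar\partial\bar\partial^*G) \in \Psi^0.
\]
This is a self-adjoint involution that commutes with $\Delta_p$. At a unit covector $v$, the symbols of the two projections are the orthogonal projections onto the forms divisible by $v^{1,0}$ and by $v^{0,1}$, respectively. Hence $\sigma_R(v) = \Lambda^p\rho_v$. The $(-1)$-eigenspace of $\Lambda^p\rho_v$ has dimension $2C_1$, so that
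\begin{equation}\label{eq:tauR}
\tau(R) = 1 - 4C_1/C_0.
\end{equation}
\end{construction}

\begin{lem}[A second heat invariant]\label{lem:secondheat}
If $n \ge 2$, then the trace of $e^{-t\Delta_p}$ on $\ker(R+\Id)$ is
\[
2(4\pi t)^{-n}\Bigl(C_1\Vol(X) + t\Bigl(\frac{C_1}{6} - C_2\Bigr)\int_X s\Bigr) + O(t^{2-n}).
\]
\end{lem}

\begin{proof}
Let $\mathcal A^k$ be the space of $k$-forms orthogonal to the harmonic ones, and let $\mathcal C^k := \mathcal A^k \cap \ker\partial^* \cap \ker\bar\partial^*$. The joint eigenspaces of the two projections in Construction~\ref{cons:R} give the decomposition
\[
\mathcal A^k = \mathcal C^k \oplus \partial\mathcal C^{k-1} \oplus \bar\partial\mathcal C^{k-1} \oplus \partial\bar\partial\mathcal C^{k-2}.
\]
The operators $\partial$, $\bar\partial$ and $\partial\bar\partial$ are injective on $\mathcal C^\bullet$ and commute with the Laplacian. Write $\theta_k$ and $\psi_k$ for the heat traces on $\mathcal A^k$ and $\mathcal C^k$. With a formal variable $z$, we obtain
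\[
\sum_k \theta_k z^k = (1+z)^2\sum_k \psi_k z^k.
\]
Harmonic forms contribute $O(1)$ to \eqref{eq:heat}. Fact~\ref{fact:patodi}, applied in all degrees, therefore shows that $(4\pi t)^n\sum_k\theta_k z^k$ equals
\[
(1+z)^m\Vol(X) + t\Bigl(\frac{(1+z)^m}{6} - z(1+z)^{m-2}\Bigr)\int_X s + O(t^2).
\]
The trace in question is $2\psi_{p-1}$. To compute it, divide by $(1+z)^2$ and take the coefficient of $z^{p-1}$.
\end{proof}

\begin{lem}[The wave group of $\bP^n$]\label{lem:model}
For $X = \bP^n$, there is a constant $\zeta \in S^1$ such that $\zeta e^{i\pi P} - R$ is compact.
\end{lem}

\begin{proof}
The group $U(n+1)$ acts transitively on $S\bP^n$. The geodesic $t \mapsto [\cos t : \sin t : 0 : \cdots : 0]$ closes at time $\pi$. Parallel transport along it is the differential of the transvection $\operatorname{diag}(-1,-1,1,\dots,1)$. Hence $\phi_\pi = \Id$ and $H_\pi(v) = -\rho_v$ for all $v$. By Lemma~\ref{lem:period}(\ref{it:per2}), the symbols of $e^{i\pi P}$ and $R$ differ by a scalar function of modulus one. This function is $U(n+1)$-invariant, hence constant.
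\end{proof}

\subsection{Traces of involutions}

\begin{lem}[Trace estimate]\label{lem:trace}
Let $(n,p)$ be exceptional. If $H$ is a linear involution of $\mathbb R^m$ whose eigenspaces for $+1$ and $-1$ both have dimension at least four, then $|\tr\Lambda^pH| < C_0/3$.
\end{lem}

\begin{proof}
Diagonalise $H$, and let $A \subset \{1,\dots,m\}$ index the eigenvalues $-1$. Then $\tr\Lambda^pH/C_0$ is the expected value of $(-1)^{|S\cap A|}$, where $S$ is a uniformly distributed $p$-element subset of $\{1,\dots,m\}$.

Choose four disjoint pairs, each with one element in $A$ and one outside $A$. Say that $S$ \emph{splits} a pair if it contains exactly one of its elements, and let $Z$ be the number of split pairs. On the sets with $Z>0$, exchanging the two elements of the first split pair is an involution that reverses the sign $(-1)^{|S \cap A|}$. It follows that
\[
|\tr\Lambda^pH|/C_0 \le \operatorname{Prob}(Z=0).
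\]
By Lemma~\ref{lem:arith}, a given pair is split with probability $2C_1/C_0 = 1/3$, and two given pairs are both split with probability $4C_2/C_0 < 1/9$. Thus $\mathbb E Z = 4/3$ and $\mathbb E\binom Z2 < 2/3$. The polynomial $(Z-2)(Z-3)/6$ is non-negative on the integers and equals $1$ at $0$. Therefore
\[
\operatorname{Prob}(Z=0) \le 1 - \frac23\,\mathbb E Z + \frac13\,\mathbb E\binom Z2 < 1 - \frac89 + \frac29 = \frac13. \qedhere
\]
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Proposition~\ref{prop:criterion} (``Criterion for projective space'')}
\label{ssec:proofcrit}

By Lemma~\ref{lem:ring}, we have $H^*(X,\bZ) = \bZ[h]/(h^{n+1})$. Choose the sign of $h$ so that $[\omega] = ah$ with $a>0$. Then $h^n = 1$, and $h$ is the first Chern class of an ample line bundle by Kodaira's theorem. Comparing volumes gives $a^n/n! = \pi^n/n!$, so $a = \pi$.

Write $c_1(X) = rh$. By Fact~\ref{fact:apte}, equality of the total scalar curvatures means that $r = n+1$. Kobayashi and Ochiai \cite{KO73} showed that a compact complex $n$-fold whose first Chern class is $n+1$ times that of an ample line bundle is biholomorphic to $\bP^n$. Any such biholomorphism takes $h$ to the hyperplane class, and hence $[\omega] = \pi h$ to the Fubini--Study class. \qed

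\subsection{First consequences of the spectral assumption}

The remaining proofs take place in the following setting.

\begin{setting}\label{set:main}
Let $X$ satisfy Condition~(1) of Theorem~\ref{thm:main} or the assumptions of Theorem~\ref{thm:asymp}. Abbreviate $\lambda_j := \lambda^p_j(X)$. Objects attached to $\bP^n$ carry the superscript $\circ$. With the constant $\zeta$ of Lemma~\ref{lem:model}, set
\[
U := \zeta e^{i\pi P} \qquad\text{and}\qquad U^\circ := \zeta e^{i\pi P^\circ}.
\]
The eigenvalues of these operators are $u_j := \zeta e^{i\pi\sqrt{\lambda_j}}$ and $u_j^\circ := \zeta e^{i\pi\sqrt{\lambda^\circ_j}}$.
\end{setting}

\begin{lem}[Comparison with $\bP^n$]\label{lem:compare}
In Setting~\ref{set:main}, we have $\dim X = n$, and the following hold.
\begin{enumerate}
\item\label{it:c1} As $t \downarrow 0$, we have $\sum_j |e^{-t\lambda_j} - e^{-t\lambda_j^\circ}| = o(t^{2-n})$. In particular, $a_i = a_i^\circ$ for $i = 0,1,2$, and $\Vol(X) = \Vol(\bP^n)$.
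\item\label{it:c2} We have $u_j - u_j^\circ \to 0$ and $\tau(U) = 1-4C_1/C_0$.
\item\label{it:c3} The operator $U^2 - \Id$ is compact, and $\phi_{2\pi} = \Id$.
\end{enumerate}
\end{lem}

\begin{proof}
Weyl's law determines the dimension. Item~(\ref{it:c1}) needs proof only in the situation of Theorem~\ref{thm:asymp}, where $n \ge 2$. For $t \le 1$, the $j$-th summand is at most a constant times $t\,|\lambda_j-\lambda_j^\circ|\,e^{-t\lambda_j^\circ}$. Weyl's law gives
\[
\sum_j (1+\lambda_j^\circ)^{-1}e^{-t\lambda_j^\circ} = O(t^{1-n}).
\]
Any finite number of summands contributes $O(t)$, so the claim follows from \eqref{eq:asymp}.

Next, $\sqrt{\lambda_j} - \sqrt{\lambda_j^\circ} \to 0$. This implies $u_j - u_j^\circ \to 0$ and $\tau(U) = \tau^\circ(U^\circ)$. By Lemma~\ref{lem:model}, the latter number equals $\tau^\circ(R^\circ)$, which is given by \eqref{eq:tauR}. The same lemma shows that $(u_j^\circ)^2 \to 1$. Hence $u_j^2 \to 1$, so $U^2-\Id$ is compact. Lemma~\ref{lem:period}(\ref{it:per1}) then gives $\phi_{2\pi} = \Id$.
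\end{proof}

\subsection{Proof of Proposition~\ref{prop:holonomy} (``The spectrum determines the holonomy'')}
\label{ssec:proofhol}

We use Lemma~\ref{lem:arith} throughout. Since $n \ge 3$, we are in Setting~\ref{set:main}. Lemma~\ref{lem:compare} gives $\phi_{2\pi} = \Id$ and $\tau(U) = 1/3$. By Lemma~\ref{lem:half}, we have $\phi_\pi = \Id$.

Write $H(v) := H_\pi(v)$. This is a unitary map that fixes $v$. By Lemma~\ref{lem:period}(\ref{it:per2}),
\begin{equation}\label{eq:symbolU}
\sigma_U(v) = \varepsilon(v)\cdot\Lambda^pH(v)^{-1}
\end{equation}
for a continuous function $\varepsilon\colon SX \to S^1$. As $U^2-\Id$ is compact, we have $\sigma_U^2 = \Id$, so $\Lambda^p(H(v)^2)$ is a scalar. Because $0<p<m$, this forces all complex eigenvalues of the orthogonal map $H(v)^2$ to coincide. That map fixes $v$, so $H(v)^2 = \Id$. It follows that $\varepsilon$ is constant, with value $\pm 1$.

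The $(-1)$-eigenspace $\ell_v$ of $H(v)$ is a complex subspace of $(\bC v)^\perp$ that depends continuously on $v$. Let $k \in \{0,\dots,n-1\}$ be its complex dimension. We need to show that $k = n-1$. The trace of $\Lambda^pH(v)$ depends only on $k$, so Fact~\ref{fact:wave}(\ref{it:weyl}) gives
\[
|\tr\Lambda^pH(v)| = C_0\cdot|\tau(U)| = C_0/3.
\]
This excludes $k=0$. By Lemma~\ref{lem:trace}, it also excludes $2 \le k \le n-2$.

Suppose finally that $k=1$. The geodesic with initial vector $-v$ traverses the same loop backwards, so $H(-v) = H(v)^{-1} = H(v)$, and $\ell_{-v} = \ell_v$. Lemmas~\ref{lem:ring} and \ref{lem:line} then imply that $n \equiv 2 \pmod 4$. This is impossible for an exceptional pair. Hence $k = n-1$. \qed

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:asymp} (``Spectral rigidity'')}
\label{ssec:proofmain}

Isometric manifolds have the same spectrum. It remains to show that in Setting~\ref{set:main}, the manifold $X$ is holomorphically isometric to $\bP^n$.

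\subsubsection*{Step 1: The total scalar curvature}

We claim that
\begin{equation}\label{eq:scal}
\int_X s = \int_{\bP^n} s^\circ.
\end{equation}
If $(n,p)$ is not exceptional, this follows from $a_1 = a_1^\circ$ and Fact~\ref{fact:patodi}.

Assume that $(n,p)$ is exceptional. Proposition~\ref{prop:holonomy} says that $H_\pi(v) = -\rho_v$. By \eqref{eq:symbolU}, we have $\sigma_U = \pm\sigma_R$, with a constant sign. Since $\tau(U) = 1/3 = \tau(R)$, the sign is positive, and $U-R$ is compact.

Choose an orthonormal basis of common eigenforms of $\Delta_p$ and $R$, with eigenvalues $\lambda_j$ and $r_j \in \{\pm1\}$, and do the same on $\bP^n$. The three sequences
\[
r_j - u_j, \qquad u_j - u_j^\circ, \qquad u_j^\circ - r_j^\circ
\]
tend to zero. Hence $r_j = r_j^\circ$ for all large $j$. By Lemma~\ref{lem:compare}(\ref{it:c1}),
\[
\sum_{r_j = -1} e^{-t\lambda_j} - \sum_{r^\circ_j = -1} e^{-t\lambda^\circ_j} = O(t^{2-n}).
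\]
Comparing the coefficients of $t^{1-n}$ in Lemma~\ref{lem:secondheat}, we obtain
\[
\Bigl(\frac{C_1}{6} - C_2\Bigr)\cdot\Bigl(\int_X s - \int_{\bP^n} s^\circ\Bigr) = 0.
\]
The first factor is positive by Lemma~\ref{lem:arith}, so \eqref{eq:scal} holds.

\subsubsection*{Step 2: The complex structure}

By Lemma~\ref{lem:compare} and \eqref{eq:scal}, Proposition~\ref{prop:criterion} applies. The manifold $X$ is thus biholomorphic to $\bP^n$, with the same K\"ahler class. Fact~\ref{fact:apte} gives $I_1 = I_1^\circ$ and $I_2 = I_2^\circ$.

\subsubsection*{Step 3: The metric}

Since $a_2 = a_2^\circ$, Equation~\eqref{eq:a2} now shows that $\int_X s^2 = \int_{\bP^n}(s^\circ)^2$. Together with \eqref{eq:scal} and the equality of volumes, this gives
\[
\int_X \bigl(s - 4n(n+1)\bigr)^2 = 0,
\]
so $s = 4n(n+1)$ everywhere.

We conclude as in the equality case of the Chern class inequality of Chen and Ogiue \cite{CO75}. The integral $\int_X|\Rm|^2 = I_2 - 2I_1 + \int_X s^2$ has the same value as on $\bP^n$, namely $32n(n+1)\Vol(X)$. On the other hand, orthogonal projection onto the curvature tensors of constant holomorphic sectional curvature gives the pointwise inequality
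\[
|\Rm|^2 \ge \frac{2s^2}{n(n+1)} = 32n(n+1),
\]
with equality only if $\Rm$ is such a tensor. Hence $X$ has constant holomorphic sectional curvature $4$. Being complete and simply connected, it is holomorphically isometric to $\bP^n$, \cite[Ch.~IX, \S 7]{KN69}. \qed

\section{Examples}\label{sec:examples}

\begin{example}[The exceptional pairs]
Equation~\eqref{eq:pell} is the Pell equation $(2n+1)^2 - 12(n-p)^2 = 1$. Its solutions with $n \ge 1$ are given by
\[
(2n+1) + 2|n-p|\sqrt3 = (7+4\sqrt3)^k, \qquad k \ge 1.
\]
Up to replacing $p$ by $2n-p$, the first exceptional pairs $(n,p)$ are
\[
(3,1), \qquad (48,20), \qquad (675,285), \qquad (9408,3976).
\]
\end{example}

\begin{example}[Ball quotients]
Let $(n,p)$ be exceptional, and let $Y$ be a compact $n$-dimensional K\"ahler manifold of constant holomorphic sectional curvature $-4$. At each point, the curvature tensor of $Y$ is the negative of that of $\bP^n$. Since $a_1 = 0$ and $a_2$ is quadratic in the curvature, the quotients $a_i/\Vol$ of $Y$ and $\bP^n$ agree for $i = 0,1,2$. In contrast, the coefficient of $t^{1-n}$ in Lemma~\ref{lem:secondheat} is negative for $Y$ and positive for $\bP^n$.
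\end{example}

\begin{thebibliography}{McC87}

\bibitem[Apt55]{Apt55}
M.~Apte.
\newblock Sur certaines classes caract\'eristiques des vari\'et\'es k\"ahl\'eriennes compactes.
\newblock {\em C. R. Acad. Sci. Paris}, 240:149--151, 1955.

\bibitem[Bes87]{Bes87}
A.~L. Besse.
\newblock {\em Einstein manifolds}.
\newblock Springer, Berlin, 1987.

\bibitem[Bot54]{Bot54}
R.~Bott.
\newblock On manifolds all of whose geodesics are closed.
\newblock {\em Ann. of Math. (2)}, 60:375--382, 1954.

\bibitem[CO75]{CO75}
B.-Y. Chen and K.~Ogiue.
\newblock Some characterizations of complex space forms in terms of Chern classes.
\newblock {\em Quart. J. Math. Oxford Ser. (2)}, 26:459--464, 1975.

\bibitem[CV80]{CV80}
B.-Y. Chen and L.~Vanhecke.
\newblock The spectrum of the Laplacian of K\"ahler manifolds.
\newblock {\em Proc. Amer. Math. Soc.}, 79:82--86, 1980.

\bibitem[DG75]{DG75}
J.~J. Duistermaat and V.~W. Guillemin.
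\newblock The spectrum of positive elliptic operators and periodic bicharacteristics.
\newblock {\em Invent. Math.}, 29:39--79, 1975.

\bibitem[FLS15]{FLS15}
U.~Frauenfelder, C.~Labrousse, and F.~Schlenk.
\newblock Slow volume growth for Reeb flows on spherizations and contact Bott--Samelson theorems.
\newblock {\em J. Topol. Anal.}, 7:407--451, 2015.

\bibitem[Gol84]{Gol84}
S.~I. Goldberg.
\newblock A characterization of complex projective space.
\newblock {\em C. R. Math. Rep. Acad. Sci. Canada}, 6:193--198, 1984.

\bibitem[Hel77]{Hel77}
J.~W. Helton.
\newblock An operator algebra approach to partial differential equations. Propagation of singularities and spectral theory.
\newblock {\em Indiana Univ. Math. J.}, 26:997--1018, 1977.

\bibitem[JS07]{JS07}
D.~Jakobson and A.~Strohmaier.
\newblock High energy limits of Laplace-type and Dirac-type eigenfunctions and frame flows.
\newblock {\em Comm. Math. Phys.}, 270:813--833, 2007.

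\bibitem[KN69]{KN69}
S.~Kobayashi and K.~Nomizu.
\newblock {\em Foundations of differential geometry, Vol.~II}.
\newblock Interscience, New York, 1969.

\bibitem[KO73]{KO73}
S.~Kobayashi and T.~Ochiai.
\newblock Characterizations of complex projective spaces and hyperquadrics.
\newblock {\em J. Math. Kyoto Univ.}, 13:31--47, 1973.

\bibitem[Li18a]{Li18}
P.~Li.
\newblock The spectral rigidity of complex projective spaces, revisited.
\newblock {\em Math. Z.}, 290:1115--1143, 2018.

\bibitem[Li18b]{Li18b}
P.~Li.
\newblock On the spectral rigidity of Einstein-type K\"ahler manifolds.
\newblock arXiv preprint, 2018.

\bibitem[McC87]{McC87}
J.~McCleary.
\newblock On the mod $p$ Betti numbers of loop spaces.
\newblock {\em Invent. Math.}, 87:643--654, 1987.

\bibitem[Mil63]{Mil63}
J.~Milnor.
\newblock {\em Morse theory}.
\newblock Princeton University Press, 1963.

\bibitem[MS74]{MS74}
J.~Milnor and J.~Stasheff.
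\newblock {\em Characteristic classes}.
\newblock Princeton University Press, 1974.

\bibitem[Pat70]{Pat70}
V.~K. Patodi.
\newblock Curvature and the fundamental solution of the heat operator.
\newblock {\em J. Indian Math. Soc.}, 34:269--285, 1970.

\bibitem[Sam63]{Sam63}
H.~Samelson.
\newblock On manifolds with many closed geodesics.
\newblock {\em Portugal. Math.}, 22:193--196, 1963.

\bibitem[Tan73]{Tan73}
S.~Tanno.
\newblock Eigenvalues of the Laplacian of Riemannian manifolds.
\newblock {\em T\^ohoku Math. J. (2)}, 25:391--403, 1973.

\bibitem[Tan74]{Tan74}
S.~Tanno.
\newblock The spectrum of the Laplacian for $1$-forms.
\newblock {\em Proc. Amer. Math. Soc.}, 45:125--129, 1974.

\bibitem[Zel96]{Zel96}
S.~Zelditch.
\newblock Maximally degenerate Laplacians.
\newblock {\em Ann. Inst. Fourier (Grenoble)}, 46:547--587, 1996.

\end{thebibliography}

\end{document}
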